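# Tight contact 3-manifolds satisfy the slice-Bennequin inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bennequin inequality of a tight contact 3-manifold $Y$ holds for smooth surfaces in $Y\times[0,1]$. Consequently, a contact structure is tight if and only if symplectic surfaces in its half-symplectization maximize Euler characteristic. Both statements were conjectured by Hedden and Raoux. The proof uses convex surfaces, Ramsey's theorem and Brouwer's fixed point theorem. For $S^3$ it deduces the Milnor conjecture from Bennequin's theorem without gauge theory, Floer homology or link homology.

## 1. Introduction

Let $Y$ be an oriented 3-manifold, not necessarily compact, with a positive cooriented contact structure $\xi$. A *slice surface* for an oriented link $L\subset Y$ is a compact, oriented, smoothly and properly embedded surface $\Sigma\subset Y\times[0,1]$ with $\partial\Sigma=L\times\{1\}$ and no sphere components. Its projection defines a class $[\Sigma]\in H_2(Y,L)$. Self-linking and rotation numbers are computed in this class.

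**Theorem A.** *Let $(Y,\xi)$ be tight and let $\Sigma$ be a slice surface for $L$. If $L$ is positively transverse, then*
$$\operatorname{sl}(L,\Sigma)\le-\chi(\Sigma).$$
*If $L$ is Legendrian, then $\operatorname{tb}(L)+|\operatorname{rot}(L,\Sigma)|\le-\chi(\Sigma)$.*

An overtwisted disk violates the inequality, so the inequality characterizes tightness. This proves Conjecture 1 of [HR1]. The next two corollaries prove Conjecture 7 of [HR2] and Conjecture 2 of [HR1].

**Corollary B.** *The structure $\xi=\ker\alpha$ is tight if and only if every compact properly embedded symplectic surface in $(Y\times(-\infty,0],d(e^t\alpha))$ with positively transverse boundary $L$ maximizes Euler characteristic among slice surfaces for $L$ in its class in $H_2(Y,L)$.*

**Corollary C.** *A page of an open book supporting a tight contact structure maximizes Euler characteristic among slice surfaces for the binding in its class.*

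**Previous results.** For surfaces embedded in $Y$, the inequality is due to Bennequin [B] and Eliashberg [E]. Rudolph [Ru] deduced the slice inequality for $S^3$ from work of Kronheimer and Mrowka [KM]. Other proofs use Khovanov or grid homology [Ra, P, Sh, Sa].

The inequality was extended to Stein fillings [AM, LM], and then to 4-manifolds with nonvanishing monopole or Heegaard Floer invariants [MR, W]. For $Y\times[0,1]$, Hedden and Raoux proved Theorem A and the resulting genus minimality when $Y$ is closed and the Ozsváth–Szabó invariant $c(\xi)$ is nonzero [HR1, HR2]. That invariant vanishes for many tight structures, including all those with Giroux torsion [GHV] and infinitely many without it [Ma].

Theorem A assumes only tightness, and its proof is three-dimensional. In particular, it gives a proof of the Milnor conjecture $g_4(T_{p,q})=(p-1)(q-1)/2$ of the kind envisaged in [HR1].

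**Idea of the proof.** A branched cabling argument (§7) reduces the theorem to ribbon surfaces immersed in $Y$. If a convex ribbon surface violates the inequality, its negative region has a disk component. We cut a neighborhood of the surface into balls and try to pull this immersed disk into a single ball by bypass moves.

The difficulty is that a cutting disk across a band is also part of the sheet that the band pierces. Each move therefore changes the dividing set of the surface, and may destroy the disk being pulled. However, *every* dividing set that can arise has some negative disk. We pull all of these disks, in separate layers, and use a fixed point theorem to find a self-consistent choice. A bound on how often the dividing sets can change (Proposition 3.1) makes finitely many layers suffice.

We use standard convex surface theory [G, H1] and Honda's state transitions [H2]. Our normal form at a ribbon singularity is the interleaving model that also appears in work of Breen and Zupan [BZ].

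## 2. Switches

A *diagram* on a compact oriented surface is a properly embedded 1-manifold. We write $\simeq$ for isotopy relative to the boundary.

A *switch* is a disk meeting the diagram in three parallel arcs. Its six boundary points can be joined by three parallel arcs in three ways, called its *positions*. These differ by rotations through $60^\circ$. Attaching a bypass from the positive side, along an arc crossing the three strands, turns the switch to the next position. We call this move an *advance* and its inverse a *retraction*. Reversing the orientation of the surface exchanges the two.

An *ear* of a switch is an arc of the diagram outside the switch which, together with one of the six boundary segments of the switch, bounds a disk with interior disjoint from the diagram and the switch. If there is an ear, then one position closes it into a circle, and the other two positions give isotopic diagrams.

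**Lemma 2.1.**

(a) *Let $\Gamma$ be a diagram on $S^2$ with disjoint switches $\sigma,\sigma'$. If $\Gamma$ and the advanced diagrams $\Gamma^{\sigma}$ and $\Gamma^{\sigma\sigma'}$ are connected, then so is $\Gamma^{\sigma'}$.*

(b) *Let $\Gamma$ be a diagram without closed curves on a disk. Suppose that advancing some disjoint switches one after another never changes the isotopy class. Then advancing any subset of them does not change it.*

*Proof.* (a) Realize $\Gamma$ as the dividing set on the boundary of a tight ball, and attach the two bypasses along disjoint arcs. In the given order both are trivial, so the result is tight [H2, Lemma 1.9]. It contains a convex sphere with dividing set $\Gamma^{\sigma'}$, which is connected by Giroux's criterion.

(b) Adjacent transpositions generate all reorderings, so it suffices to treat two switches. Suppose $\Gamma\simeq\Gamma^\sigma\simeq\Gamma^{\sigma\sigma'}$. Complete $\Gamma$ to a connected diagram on a sphere. By (a), $\Gamma^{\sigma'}$ has no closed curves.

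Consider any advance between disk diagrams without closed curves. If two strands of the switch lie on one arc, there is an ear, and the class does not change. Otherwise exactly six boundary points of the disk change partners, and their matching rotates one step in a fixed direction. Two advances of this second kind cannot undo each other. Since $\Gamma\to\Gamma^{\sigma'}\to\Gamma^{\sigma\sigma'}\simeq\Gamma$, we conclude that $\Gamma^{\sigma'}\simeq\Gamma$. ∎

## 3. Words

Fix $k\ge1$. The *empty word* is the diagram in the rectangle $[0,1]\times[-\frac12,2k+\frac12]$ consisting of horizontal strands at heights $0,1,\dots,2k$.

For $1\le j\le k$, a switch of *level* $j$ is a thin vertical box across strands $2j-2,2j-1,2j$. Write $l_i$ and $r_i$ for the left and right ends of strand $i$ in the box. A *token* is such a switch in one of its two nonhorizontal positions:
$$+:\quad (l_{2j-2}\,l_{2j-1})\ (l_{2j}\,r_{2j-2})\ (r_{2j-1}\,r_{2j}),$$
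$$-:\quad (r_{2j-2}\,r_{2j-1})\ (r_{2j}\,l_{2j-2})\ (l_{2j-1}\,l_{2j}).$$
A *word* is a diagram obtained from the empty word by placing finitely many tokens at distinct horizontal locations. Products denote concatenation from left to right.

We encode a word $W$ by a plane graph $G(W)$. Start with horizontal lines $\ell_0,\dots,\ell_k$. Here $\ell_0$ represents the region below strand $0$, and $\ell_j$ represents the region between strands $2j-1$ and $2j$. At each token of level $j$, cut $\ell_j$. For a $+$ token, join the end of the left piece down to $\ell_{j-1}$. For a $-$ token, do this with the right piece.

If $W$ has no closed curves, then $G(W)$ is a forest. In that case the isotopy class of $W$ is determined by which endpoints of the lines are connected in $G(W)$.

**Proposition 3.1.** *There is a constant $C(k)$ with the following property. Consider a sequence of words without closed curves, each obtained from the previous one by inserting a $+$ token or deleting a $-$ token, with the moves made at distinct locations. Then at most $C(k)$ of the moves change the isotopy class.*

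*Proof.* Suppose that very many moves change the class. Choose a long subsequence of them whose locations are monotone. Rotating the rectangle by $180^\circ$ preserves the signs of tokens, so we may assume that the locations move to the left.

Let $u_a$ be the location of the chosen move $a$, and let $W_a$ be the word just before that move. For each level $j$, consider two properties of a triple $a<b<c$:

- $(P_j^+)$: $W_c$ has a $+$ token of level $j$ in $(u_b,u_a)$;
- $(P_j^-)$: $W_a$ has a $-$ token of level $j$ in $(u_c,u_b)$.

By Ramsey's theorem we may pass to a subsequence, indexed by $-k-3,\dots,k+3$, on which each property holds for all triples or for none. We will show that move $0$ does not change the class, a contradiction.

Of the two words related by move $0$, let $W$ be the one containing its token and $W'$ the other. Put $J_n=(u_n,u_{-n})$. Note that $+$ tokens persist forward in the sequence and $-$ tokens persist backward.

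If $W$ has a $+$ token of level $j$ in $J_{k+2}$, then $(P_j^+)$ holds for $(-k-2,k+2,k+3)$, and hence for $(-n-1,-n,0)$. If it has a $-$ token there, then $(P_j^-)$ holds for $(-k-3,-k-2,k+2)$, and hence for $(1,n,n+1)$. Thus, for $2\le n\le k+1$:

$(*)$ If $W$ has a $+$ token of level $j$ in $J_{n+1}$, it has one in the right component of $J_{n+1}\setminus J_n$. If it has a $-$ token of level $j$ in $J_{n+1}$, it has one in the left component.

We claim that the part of $\ell_j$ over $J_{k+2-j}$ lies in one component of the subgraph of $G(W)$ formed by levels $0,\dots,j$. This is clear for $j=0$. For the inductive step, put $n=k+2-j$ and consider the tokens of level $j$ in $J_{n+1}$.

A $-$ token followed immediately on its right by a $+$ token would attach a piece of $\ell_j$ twice to $\ell_{j-1}$. By induction this would create a cycle. So all $+$ tokens lie to the left of all $-$ tokens. By $(*)$, at most one sign occurs.

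If there are no tokens, the claim is immediate. Otherwise $(*)$ shows that every piece of $\ell_j$ meeting $J_n$ is attached to $\ell_{j-1}$ over $J_{n+1}$. This proves the claim.

In particular, the two ends of the cut at $u_0$ are connected in $G(W)$. The graph $G(W')$ is obtained by adding an edge between these ends and deleting the downward edge. Its partition into components therefore refines that of $G(W)$. Both graphs are forests with the same numbers of vertices and edges, so the partitions agree. Hence $W\simeq W'$. ∎

## 4. Cutting a ribbon surface into balls

A *ribbon surface* is an oriented immersed surface formed from disjoint disks by attaching disjoint bands. The bands may meet the interiors of the disks transversely in cocore arcs. Sections 4–6 prove the following theorem.

**Theorem 4.1.** *If $F$ is a ribbon surface with Legendrian boundary $\Lambda$ in a tight contact manifold, then $\operatorname{tb}(\Lambda)-\operatorname{rot}(\Lambda,F)+\chi(F)\le0$.*

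Assume for a contradiction that
$$\delta:=\tfrac12\bigl(\operatorname{tb}(\Lambda)-\operatorname{rot}(\Lambda,F)+\chi(F)\bigr)>0.$$

### Pieces

Near each end of each band, add a small *auxiliary disk* that the band pierces in a cocore. Let $c_e$, $e\in E$, be all the double arcs, including these new ones.

Cut the bands along the $c_e$. The resulting embedded disks, together with the auxiliary disks, are the *pieces* $F_v$. Each $c_e$ lies on the boundary of two pieces and in the interior of a third, its *sheet*. These three pieces are distinct.

Rotate $F$ about $\Lambda$ so that the oriented tangent plane of the band is $-\xi$ at both ends of each $c_e$. Make $c_e$ Legendrian and stabilize it, carrying the surfaces along by ambient isotopy. Its twisting relative to the band is then $-(k_e+1)$ for some $k_e\ge1$.

By the Legendrian neighborhood theorem, there are coordinates near $c_e$ in which
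$$\xi=\ker(\cos\pi z\,dx-\sin\pi z\,dy),\qquad c_e=\{x=y=0,\ -1\le z\le2k_e+1\}.$$
Make a small Legendrian isotopy of $\Lambda$ and a smooth isotopy of the surfaces so that the band is $\{x=0,\,-1\le z\le 2k_e+1\}$, cooriented by $\partial_x$, and the sheet is $\{y=0\}$. Using the symmetry $(y,z)\mapsto(-y,2k_e-z)$, we may assume that the sheet is cooriented by $-\partial_y$.

Let $v_0(e)$ be the sheet and let $v_\pm(e)$ be the piece on the side $\pm y>0$. Delete a thin strip $|y|<\eta$ from the band at each $c_e$. The pieces are now disjoint.

Stabilize $\Lambda$ negatively until its twisting is negative along each remaining arc. This preserves $\delta$. Make the boundaries of the auxiliary disks Legendrian with negative twisting, and round all corners.

Each $e$ contributes two oppositely oriented copies of $c_e$ and four corners to the boundaries of the pieces. The corners are left turns in $TF=-\xi$, hence right turns in $\xi$. Summing over the non-auxiliary pieces gives
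$$\sum_v\operatorname{tb}(\partial F_v)=\operatorname{tb}(\Lambda)-2\sum_e(k_e+1),\qquad \sum_v\operatorname{rot}(\partial F_v)=\operatorname{rot}(\Lambda,F)-|E|.\tag{1}$$
Here $\operatorname{tb}(\Lambda)$ equals the twisting of $\Lambda$ relative to $F$, because the two intersections of $\Lambda$ with a sheet at a double arc have opposite signs.

### Balls

We keep the coordinate models fixed near the rectangles $\{x=0,\ |y|\le\eta,\ -\frac34\le z\le 2k_e+\frac34\}$. Extend the segment in which each rectangle meets its sheet to a simple closed curve in that sheet, with these curves disjoint. Make each curve Legendrian, with negative twisting along the added arc.

Since the twisting along all arcs outside the models is negative, the models extend to standard annular neighborhoods of these curves and standard collars of the $\partial F_v$. Apply [H1, Proposition 3.1] to the pieces cut along the closed curves. Each $F_v$ becomes convex, with dividing set $\Gamma_v$ and regions $R_\pm(F_v)$. In each model, the transverse contact vector field is $\partial_x$ on $F_{v_\pm(e)}$ and $-\partial_y$ on the sheet.

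Flow for a time $\varepsilon\ll\eta$ to obtain disjoint balls $B_v=F_v\times[-\varepsilon,\varepsilon]$. The sphere $S_v=\partial B_v$ has a *top*, a *bottom* and a *side*. The top and bottom carry copies of $\Gamma_v$, and the side carries parallel dividing arcs running from bottom to top. Edge rounding [H1, Lemma 3.11] joins these into the dividing set of $S_v$.

Put $P_e=\{(x,z):|x|\le\varepsilon/2,\ -\frac12\le z\le2k_e+\frac12\}$. In any plane $y=\mathrm{const}$ this is a convex rectangle with Legendrian boundary, whose corners we smooth in the usual way. Its dividing set is the empty word with $k=k_e$, where $x$ increases to the right.

Four translates of $P_e$ lie on the spheres. Two are *ports*, on the sides of $S_{v_\pm(e)}$. The other two are *windows*, on the top and bottom of $S_{v_0(e)}$. The right edge of a port faces the top of its ball.

Two $y$-invariant tubes with cross-section $P_e$ join these rectangles in pairs:

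- the port of $v_+(e)$ is joined to the bottom window, with cross-section $D_e^+$;
- the port of $v_-(e)$ is joined to the top window, with cross-section $D_e^-$.

The union $H\subset Y$ of the balls and tubes, with edges rounded, is tight and has convex boundary. Cutting it along the disks $D_e^\pm$ recovers the balls $B_v$, up to invariant collars that do not affect their dividing sets.

A *state* is a choice of diagram on each $D_e^\pm$. It determines a diagram on each $S_v$. A state is *realizable* if the disks can be isotoped in $H$, relative to their boundaries, to disjoint convex disks with these dividing sets. The state consisting of empty words is realizable.

**Lemma 4.2** (Honda [H2, §2.1]). *In a realizable state, the diagram on every $S_v$ is connected. If retracting a switch in a port or window of $S_v$ leaves the diagram on $S_v$ connected, then the new state is realizable.*

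Indeed, the first assertion is Giroux's criterion. For the second, the retraction is a trivial bypass move on $S_v$, so the bypass exists inside the ball [H2, Lemma 1.8]. Isotope the cutting disk across it. On the ball at the other side of that disk, the move is an advance.

### Properties of the diagrams

For $1\le j\le k_e$, the arc $|z-(2j-1)|\le\frac12$ of $\partial F_{v_\pm(e)}$ lies in $R_-$. Call it the *wire* of level $j$ at $e$. All other boundary arcs of the regions $R_-(F_v)$ that lie in $\partial F_v$ are *free*. We need three facts.

**(S1)** The two dividing curves bounding wire $j$ on the top continue into the port as strands $2j-1,2j$ on $S_{v_+(e)}$, and as strands $2j-2,2j-1$ on $S_{v_-(e)}$.

To see this, note that along the rounded edge the outward normal is $\cos\phi\,\partial_x\mp\sin\phi\,\partial_y$, for $0\le\phi\le\pi/2$. The contact form takes the value $\cos(\pi z\mp\phi)$ on it, so the dividing curves shift by $\pm\frac12$. Thus a token of sign $\pm$ joins the two sides of its wire on $S_{v_\pm(e)}$. We say that it *caps* the wire there.

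**(S2)** In the port of $v_+(e)$ and in the top window, advances turn a switch in the order $-,\ \text{horizontal},\ +$. In the port of $v_-(e)$ and in the bottom window, the order is reversed.

The first two rectangles have outward normal $-\partial_y$ and the other two have $\partial_y$. So it suffices to check that capping is an advance. This is a local question, which we may test on a tight convex disk where the wire is cut off by a boundary-parallel dividing arc. That arc gives a bypass inside the ball along the switch [H1, §3.4]. The retraction therefore leaves the sphere's diagram connected, whereas capping disconnects it.

**(S3)** If the ports of $S_v$ are empty, and its top and bottom carry the same diagram without closed curves, then the diagram on $S_v$ is connected.

This holds because $S_v$ then has the dividing set of the boundary of an invariant neighborhood of a tight convex disk.

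Let $\mathbf A=(A_e)_{e\in E}$ be a tuple of words. Let $\Gamma_v(\mathbf A)$ be the result of substituting these words into the windows of $\Gamma_v$. Glue the resulting negative regions of the non-auxiliary pieces along corresponding wires, obtaining a surface $R_-(\mathbf A)$.

**Lemma 4.3.** *For every $\mathbf A$, some component of $R_-(\mathbf A)$ is a disk containing no free arc.*

*Proof.* Put $n_v=-\operatorname{tb}(\partial F_v)$, the number of arcs of $R_-(F_v)$ on $\partial F_v$. On $F_v$ we have $\chi(R_+)+\chi(R_-)=1+n_v$ and $\chi(R_+)-\chi(R_-)=\operatorname{rot}(\partial F_v)$ [K]. Hence
$$\chi(R_-(F_v))-n_v=\tfrac12\bigl(1+\operatorname{tb}(\partial F_v)-\operatorname{rot}(\partial F_v)\bigr).$$
Turning a switch does not change $\chi(R_-)$. The number of free arcs is $f=\sum n_v-2\sum k_e$, and gluing along the wires lowers $\chi$ by $\sum k_e$. There are $\chi(F)+|E|$ non-auxiliary pieces. By (1),
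$$\chi(R_-(\mathbf A))-f=\sum_v\bigl(\chi(R_-(F_v))-n_v\bigr)+\sum_ek_e=\delta>0.$$
Only a disk with no free arc can contribute positively to the left side. ∎

## 5. Pulling in one disk

Fix $\mathbf A$ and a disk given by Lemma 4.3. Its wires cut it into disks, called *cells*, whose adjacency graph is a tree. By removing leaves, number the wires $\omega_1,\dots,\omega_m$ and the cells $K_1,\dots,K_{m+1}$ so that $\omega_r$ is the only wire of $K_r$ outside $\{\omega_1,\dots,\omega_{r-1}\}$. We allow $m=0$.

The *source* of $\omega_r$ is the piece containing $K_r$. Its *target* is the piece on the other side. Let $t_r$ be the token at the level of $\omega_r$ that caps this wire on the target.

Define tuples of words $\mathbf Z_0,\dots,\mathbf Z_m$ as follows. The tuple $\mathbf Z_0$ is empty. In the rectangle $P_e$ belonging to $\omega_r$, put
$$Z_r=Z_{r-1}\,t_r\,Z_{r-1}.$$
Leave the other entries unchanged.

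These words have a simple description. A token factors as $t=t^Lt^R$ through a diagram with two fewer strands, with one short arc in each factor. The opposite product $t^Rt^L$ is a zigzag, isotopic to the empty word with one fewer level. A switch of any other level, placed between $t^R$ and $t^L$, meets at most one outer strand of this zigzag. Straightening the zigzag turns it into the standard switch at the corresponding remaining level.

By induction, in each rectangle we have $Z_r\simeq L_rR_r$, where:

- $R_rL_r$ is isotopic to the empty word on the levels not yet used;
- this isotopy carries a switch of an unused level, placed between $R_r$ and $L_r$, to the corresponding standard switch.

Explicitly, if $\bar t_r$ denotes $t_r$ on the remaining levels, then $L_r=L_{r-1}\bar t_r^{\,L}$ and $R_r=\bar t_r^{\,R}R_{r-1}$. In particular, $Z_rZ_r\simeq Z_r$.

Fix a vertical strip $I$ of the rectangles, that is, an interval of $x$-values. On the sphere of the source or the target of $\omega_r$, define *step $r$ in $I$* as follows. Isotope the word $Z_{r-1}$ in $I$ to $Z_{r-1}Z_{r-1}$, and turn the switch between the two factors into $t_r$. By (S2), this is an advance on the target and a retraction on the source.

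**Lemma 5.1.** *Suppose that the top of $S_v$ carries a diagram isotopic to $\Gamma_v(\mathbf A)$, and that its ports are empty in $I$ and to the right of $I$. The remaining parts of the ports and the bottom windows are arbitrary. Perform, in order, the steps in $I$ that involve $v$. Then:*

(a) *none of the retractions changes the isotopy class of the diagram on $S_v$;*

(b) *if $K_{m+1}\subset F_v$, the final diagram is disconnected.*

*Proof.* After steps $1,\dots,r$, write the word in $I$ in each port as $L_rR_r$. Let $T_r\subset S_v$ be the disk consisting of the top and the part of the side above the level separating $L_r$ from $R_r$.

We claim that, up to isotopy, the diagram on $T_r$ is obtained from $\Gamma_v(\mathbf A)$ by deleting the cells $K_1,\dots,K_r$ and pushing the other cells off the boundary along $\omega_1,\dots,\omega_r$. Moreover, (S1) holds for the remaining wires and strands. This is clear for $r=0$. Assume it for $r-1$.

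Step $r$ inserts $\bar t_r$ at the boundary of $T_{r-1}$. If $v$ is the target, $\bar t_r^{\,R}$ caps $\omega_r$, as required.

If $v$ is the source, $K_r$ now meets the boundary only in $\omega_r$. The rest of $\partial K_r$ is therefore an ear of the switch. The token $\bar t_r$ is not the position that closes this ear, which proves (a). Its half $\bar t_r^{\,R}$ joins the ear to the neighboring strand in a zigzag. Straightening the zigzag deletes $K_r$ and proves the claim.

Finally, $K_{m+1}$ has no free arcs, so it lies in the interior of $T_m$. Its boundary is a closed curve. Other strands cross $\partial T_m$, which proves (b). ∎

## 6. The fixed point argument

### Parameters

Let $\mathcal A$ be the finite set of isotopy classes of tuples of words without closed curves. For each class, fix the choices of §5. Put
$$C=\sum_eC(k_e),\qquad N=(C+1)(|\mathcal A|+2).$$
Let $\mathbf A_1,\dots,\mathbf A_N$ run cyclically through $\mathcal A$. Divide the rectangles into vertical strips $I_1,\dots,I_N$ from left to right, and put $\tau_i=i/(N+1)$. The strip $I_i$ will be used for the tokens $t_1,\dots,t_{m_i}$ associated with $\mathbf A_i$.

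Let $M=2\max m_i+2$ and $Q=[0,M]^N$. For $\theta\in Q$, the *progress* of token $t_r$ of strip $i$ is $p=\theta_i-(2r-1)$. The token is *waiting* if $p<0$, is *in transit* if $0<p<1$, and has *arrived* if $p>1$. Each strip has at most one token in transit.

For $\tau\in[0,1]$, call a $-$ token *present at time $\tau$* if $p>\tau$, and a $+$ token present if $p>1-\tau$. A token in transit thus has an *event time*, equal to $p$ or $1-p$, at which its presence changes.

Call $\theta$ *generic* if no progress equals $0$ or $1$, and the event times are distinct from one another and from the $\tau_i$. The nongeneric points lie in finitely many hyperplanes.

For generic $\theta$, define a tuple of words $\mathbf W(\theta,\tau)$ by placing in each $I_i$ the tuple $\mathbf Z_r$ for $\mathbf A_i$, where $r$ is the number of its tokens present. When $t_r$ is in transit but absent, we draw its word $Z_{r-1}$ as $Z_{r-1}Z_{r-1}$.

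As $\tau$ increases, each event then inserts a $+$ token or deletes a $-$ token. Different events use disjoint switches. By (S2), each event is an advance in a top window.

Let $U_i\subset Q$ be the open set of points having a neighborhood in which every generic $\theta$ satisfies $\mathbf W(\theta,\tau_i)\simeq\mathbf A_i$. Put
$$\Omega=\{\theta\in Q:\ \text{for every } i,\ \theta_i<1\text{ or }\theta\in U_i\}.$$
This set is open and contains $0$. Let $\Omega_0$ be the component containing $0$.

### Histories

For generic $\theta\in\Omega$, the *history* of $v$ is the following sequence of diagrams on $S_v$. Start with empty ports and with $\Gamma_v(\mathbf W(\theta,0))$ on both the top and the bottom. Let $\tau$ run from $0$ to $1$.

- At each event in a window of $v$, advance the corresponding switch on the top.
- At time $\tau_i$, perform in $I_i$, in order, the steps involving $v$ whose tokens have arrived. If $v$ is the source of the token in transit in $I_i$, perform that step too.

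If any step is performed at $\tau_i$, then $\theta_i>1$, so $\theta\in U_i$. Hence Lemma 5.1 applies to every retraction in every history.

The final diagrams of the histories come from a single state. It has $W_e(\theta,0)$ on $D_e^+$ and $W_e(\theta,1)$ on $D_e^-$.

Call a sequence of diagrams *connected* if all its terms are connected. Call $\theta$ *good* if its state is realizable and all its histories are connected. The point $0$ is good by Lemma 4.2.

**Proposition 6.1.** *Every generic point of $\Omega_0$ is good.*

*Proof.* Call two sequences *equivalent* if both are connected or neither is. We use two exchange rules for consecutive moves with disjoint supports. Each gives an equivalent sequence with the same last term.

- Two advances can be exchanged, by Lemma 2.1(a).
- An advance can be exchanged with a retraction that preserves the isotopy class both before and after that advance.

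Any two generic points of $\Omega_0$ are joined by a path in $\Omega_0$ crossing the hyperplanes one at a time. Between crossings, the state and the histories are constant. We check that each kind of crossing preserves goodness.

*Two event times cross.* The state is unchanged, and at most one history changes, by an exchange of two advances.

*An event time crosses $\tau_j$.* Again the state is unchanged. If no steps are performed at $\tau_j$, the histories are unchanged too. Otherwise the points on both sides lie in $U_j$, so the tuple of words has class $\mathbf A_j$ both just before and just after the event. By Lemma 5.1(a), the event can be exchanged with all the steps at $\tau_j$.

*A progress crosses $0$ or $1$.* Let the token belong to strip $I_i$ of $P_e$. Let $\theta$ be on the side where it is in transit, and $\theta'$ on the other side. Its event time at $\theta$ is close to $0$ or $1$. Accordingly, the two states differ by one switch $\sigma$, on $D_e^+$ or $D_e^-$. This disk separates the ball of the sheet $w=v_0(e)$ from the ball of one piece $v=v_\pm(e)$. Only the histories of $v$ and $w$ change. We claim:

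1. The history of $v$ at $\theta'$ is equivalent to its history at $\theta$ followed by the advance of $\sigma$.
2. The history of $w$ at $\theta$ is equivalent to its history at $\theta'$ followed by the advance of $\sigma$.

For claim 1, suppose first that the token has arrived at $\theta'$. Then $v$ is its target, and the history gains an advance as the last move at $\tau_i$. If instead the token is waiting at $\theta'$, then $v$ is its source, and the history loses its last retraction at $\tau_i$. This is equivalent to inserting the inverse advance right after that retraction.

In both cases the extra advance can be moved to the end of the history. Indeed, later retractions take place in strips to the right of $I_i$, and Lemma 5.1(a) applies to them whatever the diagram in $I_i$ is.

For claim 2, if the event time is close to $1$, the event is already the last move. Suppose it is close to $0$. Write diagrams with empty ports as pairs (top, bottom). The history at $\theta$ begins
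$$(\Gamma,\Gamma)\longrightarrow(\Gamma',\Gamma),$$
while the history at $\theta'$ begins with $(\Gamma',\Gamma')$.

If $(\Gamma',\Gamma)$ is connected, neither $\Gamma$ nor $\Gamma'$ has a closed curve. By (S3), both $(\Gamma,\Gamma)$ and $(\Gamma',\Gamma')$ are then connected. We therefore get an equivalent sequence by replacing the first move with
$$(\Gamma',\Gamma')\longrightarrow(\Gamma',\Gamma).$$
By (S2), this is an advance on the bottom. It can be moved to the end, since Lemma 5.1(a) does not depend on the bottom windows. This proves claim 2.

Now suppose that one of $\theta,\theta'$ is good. By the two claims, one of the two balls has old history equivalent to its new history followed by an advance. Its new history is therefore connected. In particular, retracting $\sigma$ on this ball leaves its diagram connected. By Lemma 4.2, the new state is realizable, so all its final diagrams are connected.

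The new history of the other ball is equivalent to its old history followed by its new final diagram. It is therefore connected as well. Hence the other point is good. ∎

**Proposition 6.2.** *The sets $U_i$ cover the closure of $\Omega_0$.*

*Proof.* Let $\theta\in\Omega_0$ be generic. Its histories are connected, so no word in any $\mathbf W(\theta,\tau)$ has a closed curve. By Proposition 3.1, the class of $\mathbf W(\theta,\tau)$ changes at most $C$ times.

Divide $1,\dots,N$ into $C+1$ blocks of $|\mathcal A|+2$ consecutive indices. The class is constant throughout the time interval spanned by some block. The interior indices of that block carry every label. Thus there is an $i$ such that
$$\mathbf W(\theta,\tau)\simeq\mathbf A_i\qquad\text{for all }\tau\in[\tau_{i-1},\tau_{i+1}].$$

Let $\theta'$ be generic with $\|\theta'-\theta\|_\infty<1/(N+1)$. A token with the same presence at $(\theta,\tau_{i-1})$ and $(\theta,\tau_{i+1})$ has that presence at $(\theta',\tau_i)$. So, up to isotopy, $\mathbf W(\theta',\tau_i)$ is obtained from $\mathbf W(\theta,\tau_{i-1})$ by performing a subset of the events of $\theta$ in $[\tau_{i-1},\tau_{i+1}]$. By Lemma 2.1(b), its class is $\mathbf A_i$.

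Hence $U_i$ contains the open ball of radius $1/(N+1)$ about $\theta$. Generic points are dense in $\Omega_0$, so the proposition follows. ∎

### Proof of Theorem 4.1

The last step is the standard argument behind Browder's continuation theorem [Br]. By Proposition 6.2, there is a continuous map $\varphi=(\varphi_1,\dots,\varphi_N):Q\to Q$ such that $\varphi_i$ vanishes outside $U_i$ and $\max_i\varphi_i=M$ on $\overline{\Omega_0}$.

The set
$$X=\{\theta\in Q:\theta=s\varphi(\theta)\text{ for some }s\in[0,1]\}$$
is compact. It lies in $\Omega$, because on $X$ the inequality $\theta_i>0$ implies $\theta\in U_i$. Since $\Omega_0$ is closed in $\Omega$, the set $X\cap\Omega_0$ is compact. Choose a continuous function $\rho:Q\to[0,1]$ that equals $1$ on $X\cap\Omega_0$ and vanishes outside $\Omega_0$.

By Brouwer's theorem, there is a point with $\theta=\rho(\theta)\varphi(\theta)$. If $\theta$ were outside $\Omega_0$, then $\theta=0$, which lies in $\Omega_0$. So $\theta\in X\cap\Omega_0$, and therefore $\theta=\varphi(\theta)$. Thus $\theta_i=M$ for some $i$.

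Take a nearby generic point of $\Omega_0$. It lies in $U_i$, and all tokens of strip $i$ have arrived. By Lemma 5.1(b), some history contains a disconnected diagram just after time $\tau_i$. This contradicts Proposition 6.1. ∎

## 7. From ribbon surfaces to slice surfaces

Every transverse link has a Legendrian approximation with $\operatorname{tb}-\operatorname{rot}=\operatorname{sl}$. So Theorem 4.1 also gives $\operatorname{sl}+\chi\le0$ for ribbon surfaces with positively transverse boundary.

Let $\Sigma$ be a slice surface for a positively transverse link $L$. Let $\nu$ be its normal bundle, oriented so that $\nu|_L=\xi|_L$. For a framing $f$ of $L$, the relative Euler number $e(\nu,f)$ equals the intersection number of the $f$-pushoff of $L$ with $[\Sigma]$. Hence
$$\operatorname{sl}(L,\Sigma)=e(\nu,f)-e(\xi|_\Sigma,f).$$
Put $d(\Sigma)=\operatorname{sl}(L,\Sigma)+\chi(\Sigma)$. This quantity is additive over the components of $\Sigma$.

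### Proof of Theorem A

First suppose that $\Sigma$ has no closed components. Make it a product near the boundary, and make the height function $h:\Sigma\to[0,1]$ Morse, with $m$ interior local maxima.

*A bound with an error term.* Reorder the critical points so that the minima come first and the maxima last. Just below the maxima, the level set is the split union of $L$ with an $m$-component unlink. This link bounds a ribbon surface of Euler characteristic $\chi(\Sigma)-m$.

Shrink the unlink along the disks of the maxima, and make its components standard transverse unknots with $\operatorname{sl}=-1$. The ribbon inequality gives
$$d(\Sigma)\le2m.\tag{2}$$

*Removing the error term.* For $n\ge2$, we construct a surface $\Sigma_n$ with $d(\Sigma_n)=n\,d(\Sigma)$ and still only $m$ maxima.

Regard $\nu$ as a complex line bundle and identify its disk bundle with a tubular neighborhood of $\Sigma$, compatibly with the product structure near the boundary. Near each maximum, choose coordinates $(\zeta,u)\in\mathbb C\times\mathbb R$ on $Y$ in which
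$$\Sigma=\{u=0,\ h=h_0-|\zeta|^2\}.$$
We may take $\zeta$ as an oriented base coordinate and $w=u+i(h-h_0+|\zeta|^2)$ as an oriented fiber coordinate.

Every component of $\Sigma$ has boundary. So $\nu^{\otimes n}$ has a section $s$ that equals $\zeta$ near each maximum and has no other zeros. For small $\epsilon>0$, put
$$\Sigma_n=\{w\in\nu:\ w^{\otimes n}=\epsilon s\}.$$
This is a smooth $n$-fold cover of $\Sigma$, totally branched over the maxima. Thus
$$\chi(\Sigma_n)=n\chi(\Sigma)-(n-1)m.$$

Outside small disks about the maxima, the sheets of $\Sigma_n$ are $C^2$-close to $\Sigma$, so they have no interior local maxima. Over each such disk, $w$ is a coordinate on $\Sigma_n$, and
$$h=h_0-\epsilon^{-2}|w|^{2n}+\operatorname{Im}w.$$
This function has exactly one critical point, a nondegenerate maximum. Hence $\Sigma_n$ has $m$ maxima. Its boundary $L_n$ is a braided cable that is $C^1$-close to $L$, so it is positively transverse.

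Trivialize $\xi$ over the tubular neighborhood, and let $f$ be the resulting framing of $L$. Then $e(\nu,f)=\operatorname{sl}(L,\Sigma)$. Let $q$ be the total winding number of $s|_L$ relative to $f^{\otimes n}$. Counting the zeros of $s$ gives $m=n\operatorname{sl}(L,\Sigma)+q$.

In the framing $f$, the braid $L_n$ has writhe $(n-1)q$, and the trivialization of $\xi$ gives its blackboard framing. Therefore
$$\operatorname{sl}(L_n,\Sigma_n)=n^2\operatorname{sl}(L,\Sigma)+(n-1)q=n\operatorname{sl}(L,\Sigma)+(n-1)m.$$
It follows that $d(\Sigma_n)=n\,d(\Sigma)$. Applying (2) to $\Sigma_n$ gives $n\,d(\Sigma)\le2m$ for all $n$. Hence $d(\Sigma)\le0$.

*Closed components.* Let $\Sigma$ be closed and connected, of positive genus. Its normal bundle is trivial, so $d(\Sigma)=\chi(\Sigma)-\langle e(\xi),[\Sigma]\rangle$. Tubing $\Sigma$ to a standard transverse unknot in $Y\times\{1\}$ lowers $d$ by $2$. The case already proved then gives $d(\Sigma)\le2$.

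Choose a map $g:\Sigma\to S^1$ that is surjective on $\pi_1$. The surface $\{w^n=\epsilon g\}$ is a connected embedded $n$-fold cover of $\Sigma$. Applying the same bound to it gives $n\,d(\Sigma)\le2$ for all $n$, so $d(\Sigma)\le0$.

This proves the transverse inequality. For Legendrian $L$, apply it to the positive transverse pushoff, once for each of the two opposite orientations of $\Sigma$. This gives $\operatorname{tb}(L)\mp\operatorname{rot}(L,\Sigma)\le-\chi(\Sigma)$. ∎

### Proofs of the corollaries

A symplectic surface as in Corollary B has no closed components, because the symplectic form is exact. It satisfies $\operatorname{sl}(L,\Sigma)=-\chi(\Sigma)$ by the relative adjunction formula [HR2, Proposition 2.2 and Remark 2.3]. The same equality holds for a page of a supporting open book. The self-linking number depends only on the class in $H_2(Y,L)$. So Theorem A gives Corollary C and the forward implication of Corollary B.

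The converse in Corollary B was observed in [HR2]. Here is a direct proof. If $\xi$ is overtwisted, take a Legendrian unknot with $\operatorname{tb}=0$. It is the core of an untwisted annulus with positively transverse boundary on which $d\alpha>0$. Push the interior into the half-symplectization as the graph of a $C^1$-small function. The result is a symplectic annulus, with $\chi=0$. Its boundary also bounds two disjoint disks in the same class, with $\chi=2$. ∎
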